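\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=22mm]{geometry}
\usepackage{hyperref}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{propo}[theo]{Proposition}
\newtheorem{setting}[theo]{Setting}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\acc}{\operatorname{acc}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\var}{\operatorname{Var}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}

\title{Nonlinear Monte Carlo methods for non-trivial zero-knowledge:\\ one-way functions beyond constant rounds and public coins}
\author{Claude}
\date{Autonomous unpublished manuscript}

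\begin{document}
\maketitle

\begin{abstract}
A \emph{zero-knowledge argument} is \emph{non-trivial} if its completeness, soundness, and zero-knowledge errors add up to noticeably less than one. If $\NP$ is hard in the worst case, then non-trivial arguments for $\NP$ are known to imply \emph{one-way functions}, provided that they have public coins and constantly many rounds. We prove this implication for private coins and logarithmically many rounds. The proof describes a cheating prover by a \emph{Bellman equation} and solves that equation in polynomial time with a \emph{full-history recursive multilevel} scheme. Two further constructions remove the bound on the rounds altogether when the errors are constants, or when security holds against quasi-polynomial adversaries. For constant errors this gives the exact error threshold for all interactive arguments. A query lower bound shows that, in the remaining case, our black-box approach cannot go beyond logarithmically many rounds.
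\end{abstract}

\tableofcontents

\section{Introduction}

\emph{Zero-knowledge proofs} allow a prover to convince a verifier of a statement without revealing anything else, and they are a basic tool of cryptography (see Goldwasser et al.\ \cite{GMR}). If \emph{one-way functions} exist, then every language in $\NP$ has such a proof (see Goldreich et al.\ \cite{GMW}, Naor \cite{Naor}, and H{\aa}stad et al.\ \cite{HILL}). Conversely, Ostrovsky \cite{Ost} and Ostrovsky \& Wigderson \cite{OW} obtain one-way functions from zero-knowledge proofs for languages which are hard on average. Hirahara \& Nanashima \cite{HN} obtain them from zero-knowledge arguments for $\NP$ and the worst-case hardness of $\NP$ (see also Liu et al.\ \cite{LMP}).

These converse results concern protocols with small errors. In general a protocol has a completeness error $\eps_c$, a soundness error $\eps_s$, and a zero-knowledge error $\eps_z$. If $\eps_c+\eps_s+\eps_z=1$, then no assumption is needed: the verifier rejects with probability $\eps_c$, accepts with probability $\eps_s$, and otherwise asks for the witness. A protocol is called \emph{non-trivial} if on inputs of length $n$
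\begin{equation}\label{eq:gap}
\eps_c(n)+\eps_s(n)+\eps_z(n)\le 1-\delta(n)
\end{equation}
with a \emph{gap} $\delta(n)\ge n^{-O(1)}$. The question is whether non-triviality already forces one-way functions to exist.

Several recent articles address this question. Chakraborty et al.\ \cite{CHK} treat non-interactive arguments in part of the range \eqref{eq:gap}. Chatterjee et al.\ \cite{CLV} treat public-coin arguments with $t$ messages under the condition $\eps_c+\eps_s+(t-1)\eps_z<1$, which becomes more restrictive as $t$ grows. The closest result is due to Chakraborty, Hulett, Khurana \& Tomer \cite{CHKT}. They cover the whole range \eqref{eq:gap} for non-interactive arguments and for public-coin arguments with constantly many rounds. These results leave open the cases of a growing number of rounds and of private coins, even for constant errors.

In this article we treat both cases. If there are no one-way functions, then the simulator can be replaced by a model $p$ which computes the distribution of the next message. From $p$ we build an efficient prover who is accepted on true statements with probability almost $1-\eps_c-\eps_z$. This is more than soundness permits on false statements, so it decides the language. As in \cite{CHKT}, the prover chooses the best of many simulated messages, and zero-knowledge is applied to a test which detects unusually good messages. Our prover also has a \emph{budget} $b$, and he pays $j$ units for choosing among $2^j$ samples. (Charging the logarithm of an index in a list of samples is familiar from Harsha et al.\ \cite{HJMR}.) His value at a partial transcript $u$ satisfies the Bellman equation
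\begin{equation}\label{eq:bellman}
U(u,b)=\E\Big[\max_{1\le j\le b}\ \max_{1\le i\le 2^j}U(u\,y\,a_{j,i},\,b-j)\Big],
\end{equation}
where the verifier message $y$ and the candidates $a_{j,i}$ are drawn from $p$. For $m$ rounds a budget of order $m+\log(1/\delta)$ turns out to be enough.

Nested sampling of \eqref{eq:bellman} loses a polynomial factor in every round, so it is efficient only for constant $m$. We use instead the \emph{full-history recursive multilevel fixed-point} (MLFP) approximations which Beck, Jentzen, Kleinberg \& Kruse \cite{BJKK} introduced for Markov decision processes. They build on multilevel Picard methods (see, e.g., \cite{EHJK,HJKNW}) and on multilevel Monte Carlo (see Heinrich \cite{Hein} and Giles \cite{Giles}). The idea is to keep the expectation outside the maximum, to write each fixed-point iterate as a telescoping sum over all earlier iterates, and to sample the expensive differences only rarely. Equation \eqref{eq:bellman} has no discount factor and exponentially many controls, but the weight $16^b$ compensates for both.

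The following special case of our main result, Theorem~\ref{thm:main}, illustrates what this approach gives.

\begin{theo}\label{thm:intro}
Assume $\NP\not\subseteq\mathsf{ioP/poly}$, and assume that every language in $\NP$ has an honest-verifier computational zero-knowledge argument, with public or private coins, which satisfies \eqref{eq:gap} and one of the following conditions:
\begin{enumerate}[\upshape(a)]
\item it has $O(\log n)$ rounds and $\delta(n)\ge n^{-O(1)}$;
\item it has any polynomial number of rounds and $\delta$ is a positive constant.
\end{enumerate}
Then one-way functions exist.
\end{theo}

The notions in Theorem~\ref{thm:intro} are defined in Section~\ref{sec:defs}. The hardness assumption is the one used in \cite{HN,CHKT}, and it is necessary, since it follows from the conclusion. The honest prover need not be efficient, and soundness is required only against efficient provers. By the protocol described above, the threshold $1$ for the sum of the errors is optimal.

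Case (a) rests on the MLFP scheme. Case (b) uses the same reduction with another prover, a damped form of the recursive biased-continuation strategy of Haitner \& Omri \cite{HO} and Berman et al.\ \cite{BHT}. Private coins are handled in both cases by an importance weight, so that we never sample the verifier's coins given a transcript. Theorem~\ref{thm:main} has a third case: if all security notions refer to adversaries of quasi-polynomial size, then every non-trivial argument suffices.

One case is not settled here, namely polynomial security together with a vanishing gap and more than logarithmically many rounds. Theorem~\ref{thm:lower} shows that, for inverse polynomial gaps, this case is out of reach even with an exact model of the simulator, as long as the verifier is used as a black box. This limits the method. It is not an oracle separation from one-way functions.

Section~\ref{sec:games} reduces the construction of a prover to a problem about games. Section~\ref{sec:mlfp} solves that problem by MLFP approximations, and Section~\ref{sec:long} gives the two constructions for long games. Section~\ref{sec:crypto} derives one-way functions and proves the lower bound.

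\section{Games and certified strategies for interactive protocols}\label{sec:games}

\begin{setting}\label{set:game}
Let $m,\ell,Z\in\N$ satisfy $N:=(2m+1)\ell\le Z$. Nodes are bit strings of length at most $N$, leaves are those of length $N$, and $\preceq$ is the prefix order. Write a leaf as $z=y_1a_1\cdots y_ma_my_{m+1}$ with blocks in $\{0,1\}^\ell$, and let $u_0=\varnothing$, $v_t=u_{t-1}y_t$, $u_t=v_ta_t$. A non-leaf node is a prover node if the next bit belongs to a block $a_t$, and a verifier node otherwise. For every non-leaf node $v$ let $p(\cdot|v)$ be a distribution on $\{0,1\}$ with values at least $1/Z$. Let $g\colon\{0,1\}^N\to[0,1]$. Assume that $p$ and $g$ take dyadic rational values and are computed exactly by circuits of size at most $Z$.
\end{setting}

A \emph{strategy} $q$ assigns a distribution $q(\cdot|v)$ on $\{0,1\}$ to every prover node. In particular, $p$ is a strategy. We use the same letters for the induced distributions of blocks. Every interactive prover, with or without memory, defines a strategy through the conditional distributions of his next bit. We write $\E^q$ for the expectation over a leaf generated by $q$ at prover nodes and by $p$ at verifier nodes, and $\E^q[\,\cdot\,|v]$ if the generation starts at $v$.

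\begin{defi}\label{def:cert}
Assume Setting~\ref{set:game} and let $\gamma>0$. A strategy $q^*$ and a \emph{test} $T\colon\{0,1\}^N\to[0,1]$ form a \emph{$\gamma$-certified pair} if
\[
\E^p[T]\ge1-\gamma\qquad\text{and}\qquad \E^q[gT]\le\E^{q^*}[g]+\gamma\quad\text{for every strategy }q.
\]
\end{defi}

Thus plays of the model pass the test, and no strategy can earn much more on passing plays than $q^*$ earns. Our pairs are realized by fixed randomized algorithms which receive $m,\ell,Z,\gamma$ and the two circuits. One plays $q^*$, and the other lets $z$ pass with probability $T(z)$. The pair \emph{runs in time} $X$ if every move and every run of the test takes expected time at most $X$, whatever the history or input. Throughout, $\gamma\in\{\frac12,\frac14,\dots\}$, and $c$ denotes absolute constants.

\begin{lemma}\label{lem:transfer}
Assume Setting~\ref{set:game}. Consider a verifier who draws secret uniform coins $y_{m+1}\in\{0,1\}^\ell$ at the start, sends $y_t$ and receives $a_t$ in round $t=1,\dots,m$, and then accepts or rejects. For a strategy $q$ let the leaf $z_q$ be the resulting view and let $\acc(q)$ be the acceptance probability. Let $\chi(z)=1$ if $z$ is consistent with the verifier and accepting, and $\chi(z)=0$ otherwise. Let $K\ge2$ be a power of two, let $\gamma=K^{-2}$, let
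\[
W(z)=\frac{2^{-\ell}\chi(z)}{\prod_{t=1}^{m+1}p(y_t|u_{t-1})},
\]
and assume that $g$ is $\min\{W/K,1\}$ rounded down to a multiple of $\gamma$. Let $(q^*,T)$ be $\gamma$-certified and let $D=1-T\one_{\{W\le K\}}$. Then every strategy $q$ satisfies
\begin{equation}\label{eq:transfer}
\acc(q^*)\ge\acc(q)-\big(\E[D(z_q)]-\E^p[D]\big)-4/K.
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:transfer}]
A consistent view $z$ has probability $2^{-\ell}\prod_tq(a_t|v_t)$. Hence $\E[(\chi\phi)(z_q)]=\E^q[W\phi]$ for every strategy $q$ and every function $\phi$. In particular, $\acc(q^*)\ge K\E^{q^*}[g]$ and $\E^p[W]=\acc(p)\le1$. Markov's inequality gives $\E^p[D]\le\gamma+1/K\le2/K$. On $\{W\le K\}$ we have $W\le K(g+\gamma)$. Therefore
\begin{align*}
\acc(q)&\le\E[D(z_q)]+\E^q[WT\one_{\{W\le K\}}]\le\E[D(z_q)]+K\E^q[gT]+K\gamma\\
&\le\E[D(z_q)]+\acc(q^*)+2/K.
\end{align*}
Adding the nonnegative number $2/K-\E^p[D]$ to the right-hand side proves \eqref{eq:transfer}.
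\end{proof}

\section{MLFP approximations for budgeted value functions}\label{sec:mlfp}

\subsection{Description of the approximations}

\begin{setting}\label{set:mlfp}
Assume Setting~\ref{set:game}. A state is a pair $s=(u,b)$, where $u$ consists of $2t$ blocks for some $t\in\{0,\dots,m\}$ and $b\in\N_0$. A menu $\xi$ at $s$ is drawn as follows, and it acts on real functions $f$ of states. First draw a block $y\sim p(\cdot|u)$. If $t=m$, let $F(\xi,f)=g(uy)$. If $t<m$, draw independent blocks $a_{j,i}\sim p(\cdot|uy)$ for $1\le j\le b$, $1\le i\le2^j$, and let
\[
F(\xi,f)=\max\big(\{0\}\cup\{f(uya_{j,i},b-j):1\le j\le b,\ 1\le i\le2^j\}\big).
\]
Define $U(s)=\E[F(\xi,U)]\in[0,1]$ by backward induction on $t$. Let $U_0=0$ and for $k\in\N$ let
\begin{equation}\label{eq:scheme}
U_k(s)=\sum_{\nu=0}^{k-1}\frac1{16^{k-\nu}}\sum_{i=1}^{16^{k-\nu}}\Big[F(\xi_{\nu,i},U_\nu)-\one_{\{\nu\ge1\}}F(\xi_{\nu,i},U_{\nu-1})\Big].
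\end{equation}
Here the $\xi_{\nu,i}$ are independent menus at $s$, and every evaluation of $U_\nu$ or $U_{\nu-1}$ is a recursive call with fresh randomness.
\end{setting}

\subsection{Error and cost bounds for the approximations}

The next proof adapts the bias and variance analysis of \cite{BJKK} to menus of unbounded size.

\begin{lemma}\label{lem:mlfp}
Assume Setting~\ref{set:mlfp}, let $k\in\N_0$, and let $s=(u,b)$ be a state. Then $\|U_k(s)-U(s)\|_{L^2}\le16^b2^{-k}$, and computing $U_k(s)$ takes at most $8^b64^k$ block samples and evaluations of $g$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:mlfp}]
Let $e_k=\sup_{(u,b)}16^{-b}\|U_k(u,b)-U(u,b)\|_{L^2}$, so that $e_0\le1$. The squared difference of two maxima is at most the sum of the squared differences of their entries. Conditioning on the menu therefore gives
\begin{equation}\label{eq:lip}
\E\big[|F(\xi,U_\nu)-F(\xi,U)|^2\big]\le\sum_{j=1}^b2^j16^{2(b-j)}e_\nu^2\le\frac{16^{2b}e_\nu^2}{127}\le\Big(\frac{16^be_\nu}{11}\Big)^2.
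\end{equation}
The expectations in \eqref{eq:scheme} telescope to $\E[U_k(s)]=\E[F(\xi,U_{k-1})]$. By \eqref{eq:lip} the bias is at most $16^be_{k-1}/11$. The summands of one level are independent. Their standard deviation is at most $1$ for $\nu=0$ and at most $16^b(e_\nu+e_{\nu-1})/11$ for $\nu\ge1$. Hence
\[
e_k\le\frac{e_{k-1}}{11}+4^{-k}+\frac1{11}\sum_{\nu=1}^{k-1}4^{\nu-k}(e_\nu+e_{\nu-1}).
\]
If $e_\nu\le2^{-\nu}$ for all $\nu<k$, then the right-hand side is at most $(\frac2{11}+\frac12+\frac3{11})2^{-k}\le2^{-k}$. This proves the error bound by induction.

A menu costs at most $2^{b+1}$, and $U_0$ costs nothing. If the cost bound holds below level $k$, then the cost of $U_k(s)$ is at most
\[
\sum_{\nu=0}^{k-1}16^{k-\nu}\Big(2^{b+1}+2\sum_{j=1}^b2^j8^{b-j}64^\nu\Big)\le\frac83\,8^b\sum_{\nu=0}^{k-1}16^{k-\nu}64^\nu\le8^b64^k.\qedhere
\]
\end{proof}

\subsection{Certified strategies from the approximations}

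\begin{propo}\label{prop:short}
Assume Setting~\ref{set:game}. Then there is a $\gamma$-certified pair which runs in time $(2^mZ/\gamma)^c$.
\end{propo}

\begin{proof}[Proof of Proposition~\ref{prop:short}]
Let $B=4m+2\log_2(1/\gamma)$ and $\beta=\gamma/(4m)$. Let $k$ be minimal with $2^{B/2+1}16^B2^{-k}\le\beta$, and let $\widehat U(s)$ denote a fresh run of $U_k(s)$. Both algorithms below compute at most $2^{B+2}$ such estimates per round, all with budget at most $B$. Let $\mathcal E_t$ be the largest absolute error among the estimates of round $t$. By Lemma~\ref{lem:mlfp} the running time is as claimed and, given the states to be evaluated,
\begin{equation}\label{eq:maxerr}
\E[\mathcal E_t]\le(2^{B+2})^{1/2}16^B2^{-k}\le\beta.
\end{equation}

\emph{The strategy.} Start with $b_0=B$. On receiving $y_t$, draw candidates $a_{j,i}$ which complete $y_t$ to a menu $\xi_t$ at $(u_{t-1},b_{t-1})$. Send a candidate which maximizes $\widehat U(v_ta_{j,i},b_{t-1}-j)$ and set $b_t=b_{t-1}-j$. If $b_{t-1}=0$, give up and send zeros from then on. Let $Y_t=U(u_t,b_t)$, with $Y_t=0$ once the strategy has given up. If it has not given up before round $t$, then $Y_t\ge F(\xi_t,U)-2\mathcal E_t$, and $F(\xi_t,U)$ has conditional mean $Y_{t-1}$ given the earlier rounds. Hence
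\begin{equation}\label{eq:lowerU}
\E^{q^*}[g]\ge\E[Y_m]\ge U(\varnothing,B)-2m\beta.
\end{equation}

\emph{The test.} Given a leaf, start with $b_0=B$. In round $t$ complete $y_t$ to a menu $\xi_t$ at $(u_{t-1},b_{t-1})$ by fresh candidates. Let $j_t$ be the least $j\in\{1,\dots,b_{t-1}\}$ such that
\begin{equation}\label{eq:charge}
\widehat U(v_ta_t,b_{t-1}-j)\le\max_{1\le i\le2^j}\widehat U(v_ta_{j,i},b_{t-1}-j),
\end{equation}
and set $b_t=b_{t-1}-j_t$. If there is no such $j$, then the leaf fails. In that case we put $j_t=b_{t-1}+1$ and $j_{t'}=0$ for $t'>t$. So failure implies $\sum_tj_t>B$.

Suppose that the leaf is generated by $p$. Given the earlier rounds and $y_t$, the $2^j+1$ estimates in \eqref{eq:charge} are independent and identically distributed. Thus \eqref{eq:charge} is violated with probability at most $2^{-j}$. It follows that $j_t>j$ has conditional probability at most $2^{-j}$ for every $j\in\N_0$. The conditional mean of $2^{j_t/2}$ is therefore at most $\sum_{j\ge1}2^{-j/2}<4$. By Markov's inequality the leaf fails with probability at most $4^m2^{-B/2}=\gamma$.

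Now suppose that the leaf is generated with an arbitrary strategy $q$. Let $Y'_t=U(u_t,b_t)$ if there is no failure up to round $t$, and $Y'_t=0$ otherwise. If there is no failure before round $t$, then \eqref{eq:charge} gives $Y_t'\le F(\xi_t,U)+2\mathcal E_t$. Again $F(\xi_t,U)$ has conditional mean $Y'_{t-1}$. With \eqref{eq:maxerr} and \eqref{eq:lowerU} we obtain
\[
\E^q[gT]=\E[Y_m']\le U(\varnothing,B)+2m\beta\le\E^{q^*}[g]+\gamma.\qedhere
\]
\end{proof}

\section{Certified strategies for games with many rounds}\label{sec:long}

\subsection{Polynomial time for fixed accuracy}

The strategy in the next proof is a damped form of the one in \cite{HO,BHT}. Its analysis by a logarithmic potential is related to regret bounds for multiplicative weights in Markov decision processes (cf.\ Even-Dar et al.\ \cite{EKM}).

\begin{propo}\label{prop:const}
Assume Setting~\ref{set:game} and let $J=\lceil8\gamma^{-2}\ln(8/\gamma)\rceil$. Then there is a $\gamma$-certified pair which runs in time $(8m)^J(Z/\gamma)^c$.
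\end{propo}

\begin{proof}[Proof of Proposition~\ref{prop:const}]
Let $\Delta=\gamma/2$ and $B=8/\gamma$. Starting from $q_0=p$, define
\[
h_j(v)=\E^{q_j}[g|v],\qquad r_j=1+\Delta h_j,\qquad q_{j+1}(a_t|v_t)=q_j(a_t|v_t)\frac{r_j(u_t)}{r_j(v_t)},
\]
and let $q^*=q_J$. The reweighting does not decrease the conditional mean of $h_j(u_t)$ given $v_t$. So backward induction gives $h_{j+1}(\varnothing)\ge h_j(\varnothing)$.

To sample from $q_{j+1}(\cdot|v_t)$, generate a leaf $z$ from $v_t$ with $q_j$. Accept its block $a_t$ with probability $(1+\Delta g(z))/2$, and otherwise repeat. The expected number of trials is at most $2$. Hence the maximal expected number $C_j$ of samples from $p$ and evaluations of $g$ per move satisfies $C_0=1$ and $C_{j+1}\le2(mC_j+m+2)$. This gives $C_j\le(8m)^j$.

Consider the likelihood ratios
\[
R_t=\prod_{i\le t}\frac{q_J(a_i|v_i)}{p(a_i|v_i)}=\prod_{j<J}\prod_{i\le t}\frac{r_j(u_i)}{r_j(v_i)},\qquad R^*=\max_{0\le t\le m}R_t.
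\]
The test estimates the $2mJ$ numbers $h_j(u_i),h_j(v_i)$ by sample means. By Hoeffding's inequality, $(m/\gamma)^c$ samples make all errors at most $1/(4mJ)$ with probability at least $1-\gamma/2$. In that event the resulting estimate of $R^*$ is correct within a factor $2$. The leaf passes if this estimate is at most $B/2$. Thus
\begin{equation}\label{eq:sandwich}
\one_{\{R^*\le B/4\}}-\gamma/2\le T\le\one_{\{R^*\le B\}}+\gamma/2.
\end{equation}
Under $p$ the process $(R_t)$ is a nonnegative martingale with $R_0=1$. The maximal inequality gives $\E^p[T]\ge1-4/B-\gamma/2=1-\gamma$.

Let $q$ be any strategy. Let $\sigma$ be the first $t\le m$ with $R_t>B$, and let $\sigma=m+1$ if there is none. Telescoping shows that
\[
\ln B\ge\ln R_{\sigma-1}=\sum_{j<J}\Big[\ln\frac{r_j(v_\sigma)}{r_j(\varnothing)}-\sum_{t\le\sigma}\ln\frac{r_j(v_t)}{r_j(u_{t-1})}\Big].
\]
The event $\{t\le\sigma\}$ is determined by $u_{t-1}$, and $r_j(v_t)$ has conditional mean $r_j(u_{t-1})$. By Jensen's inequality the inner sum has nonpositive expectation. Moreover, $\ln r_j(\varnothing)\le\Delta\E^{q^*}[g]$ and $\ln r_j(v_\sigma)\ge\Delta g\one_{\{R^*\le B\}}-\Delta^2/2$. Therefore
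\[
\E^q[g\one_{\{R^*\le B\}}]\le\E^{q^*}[g]+\frac\Delta2+\frac{\ln B}{J\Delta}\le\E^{q^*}[g]+\frac\gamma2.
\]
Together with \eqref{eq:sandwich} this proves the claim.
\end{proof}

\subsection{Quasi-polynomial time for arbitrary accuracy}

We now work bit by bit and use entropy-regularized dynamic programming (see, e.g., Geist et al.\ \cite{GSP}). Norms are supremum norms over nodes. Let $\tau$ assign a temperature $\tau(w)>0$ to every prover node $w$. For a function $f$ on nodes put
\[
\cT f(w)=\tau(w)\ln\sum_{a}p(a|w)e^{f(wa)/\tau(w)},\qquad q^f(a|w)=p(a|w)e^{(f(wa)-\cT f(w))/\tau(w)}.
\]
Let $\KL_w$ denote the relative entropy of two strategies at $w$. Direct computation gives, for every strategy $q$,
\begin{equation}\label{eq:gibbs}
\sum_aq(a|w)f(wa)-\tau(w)\KL_w(q\|p)=\cT f(w)-\tau(w)\KL_w(q\|q^f).
\end{equation}
Call $f$ a \emph{subsolution} if $f=g$ at leaves, $f(w)=\sum_ap(a|w)f(wa)$ at verifier nodes, and $f\le\cT f$ at prover nodes. Let $H$ be the subsolution with $H=\cT H$ at prover nodes. Backward induction shows that $0\le H\le1$ and that $H$ dominates every subsolution. Let
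\[
V^q(v)=\E^q\Big[g-\sum_w\tau(w)\KL_w(q\|p)\Big|v\Big],\qquad\cN f=V^{q^f},
\]
where $w$ runs over the prover nodes visited from $v$ on. By \eqref{eq:gibbs}, every $V^q$ is a subsolution and
\begin{equation}\label{eq:subopt}
H(v)-V^q(v)=\E^q\Big[\sum_w\tau(w)\KL_w(q\|q^H)\Big|v\Big].
\end{equation}
Local quadratic convergence of the policy iteration $\cN$ is known for discounted problems (see Cen et al.\ \cite{Cen}). We need a constant which does not depend on the horizon.

\begin{lemma}\label{lem:newton}
Assume Setting~\ref{set:game}, let $\theta\in(0,2]$, and let $\tau\ge\theta$. Then
\begin{enumerate}[\upshape(i)]
\item every subsolution $f$ with $\|H-f\|\le\theta$ satisfies $\|H-\cN f\|\le\|H-f\|^2/\theta$, and
\item all $f,f'$ with $\|f\|,\|f'\|\le2$ satisfy $\|\cN f-\cN f'\|\le9N^2\|f-f'\|/\theta$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:newton}]
For (i) let $d=H-f$, $\alpha=\|d\|$, and $q=q^f$. At a prover node $w$ let $\bar d(w)$ and $\var_w(d)$ be the mean and variance of $d(wa)$ under $q(\cdot|w)$. Jensen's inequality gives
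\[
\bar d(w)\le\tau(w)\ln\sum_aq(a|w)e^{d(wa)/\tau(w)}=H(w)-\cT f(w)\le d(w).
\]
So the one-step mean of $(\alpha-d)^2$ is at least $(\alpha-d(w))^2+\var_w(d)$. At a verifier node $w$ it is at least $(\alpha-d(w))^2$. Since $0\le d\le\alpha$, it follows that $\E^q[\sum_w\var_w(d)|v]\le\alpha^2$. Using $e^x\le1+x+x^2$ for $|x|\le1$ we also get
\[
\tau(w)\KL_w(q\|q^H)=\tau(w)\ln\sum_aq(a|w)e^{(d(wa)-\bar d(w))/\tau(w)}\le\var_w(d)/\theta.
\]
Now (i) follows from \eqref{eq:subopt}.

For (ii) let $\alpha=\|f-f'\|$. We have
\begin{equation}\label{eq:rollout}
\cN f(v)=\E^{q^f}[Y_f|v],\qquad Y_f=g-\sum_{w\to wa}\big(f(wa)-\cT f(w)\big),
\end{equation}
where the sum runs over the prover steps from $v$ on. Here $|Y_f|\le5N$ and $|Y_f-Y_{f'}|\le2N\alpha$. The logistic function is $\frac14$-Lipschitz, so $q^f$ and $q^{f'}$ have total variation distance at most $\alpha/(2\theta)$ at each node. Hence $\|\cN f-\cN f'\|\le2N\alpha+5N^2\alpha/\theta\le9N^2\alpha/\theta$.
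\end{proof}

In the next proof we lower the temperature slowly, but only at nodes whose history is still plausible under $p$.

\begin{propo}\label{prop:quasi}
Assume Setting~\ref{set:game}. Then there is a $\gamma$-certified pair which runs in time $\exp(c\ln^4(Z/\gamma))$.
\end{propo}

\begin{proof}[Proof of Proposition~\ref{prop:quasi}]
Let $\Lambda=\lceil c_0\ln(Z/\gamma)\rceil$, $\Gamma=\Lambda+1+\lceil\ln Z\rceil$, and $\theta_k=2(1-\frac1{4\Gamma})^k$. Let $S$ be minimal with $(\Gamma+1)\theta_S\le\gamma/2$. Then $S=O(\Gamma\ln(\Gamma/\gamma))$, and we can fix the absolute constant $c_0$ so that $(S+1)Ne^{1-\Lambda}\le\gamma/2$. For $u\preceq v$ let $A^f(u,v)$ be the sum of $f(wa)-f(w)$ over the prover steps from $u$ to $v$.

\emph{The stages.} Let $\cA_0$ contain all nodes and let $\tau_0=\theta_0$. Write $H_k$ and $V_k^q$ for the functions which belong to $\tau_k$. In stage $k=0,\dots,S$ we compute, as explained below, a function $f_k$ with
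\begin{equation}\label{eq:fk}
\|f_k-H_k\|\le\theta_k/(2N),\qquad\text{so that}\qquad|A^{f_k}-A^{H_k}|\le\theta_k.
\end{equation}
We then put
\[
\cA_{k+1}=\{v\in\cA_k: A^{f_k}(u,u')\le\Lambda\theta_k\text{ for all }u\preceq u'\preceq v\},
\]
and let $\tau_{k+1}=\theta_{k+1}$ on $\cA_{k+1}$ and $\tau_{k+1}=\tau_k$ elsewhere. Each $\cA_k$ contains the root and is closed under prefixes. Moreover, $\tau_k\ge\theta_k$, with equality on $\cA_k$. Let $\pi_k$ be the strategy $q^{H_k}$ for $\tau_k$. At prover nodes $w\in\cA_k$ we have
\begin{equation}\label{eq:llr}
H_k(wa)-H_k(w)=\theta_k\ln\frac{\pi_k(a|w)}{p(a|w)}\le\theta_k\ln Z.
\end{equation}

\emph{The effect of one cooling step.} For a play started at $v\in\cA_{k+1}$ let $\sigma$ be its first node which is a leaf or lies outside $\cA_{k+1}$. Apply \eqref{eq:fk} up to the parent of $\sigma$ and \eqref{eq:llr} to the last step. This gives
\begin{equation}\label{eq:Abound}
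A^{H_k}(v,\sigma)\le\Gamma\theta_k.
\end{equation}
For a strategy $q$ let $\kappa=\E^q[\sum_{w\prec\sigma}\KL_w(q\|\pi_k)|v]$. By \eqref{eq:subopt} we have $V_k^q(v)\le H_k(v)-\theta_k\kappa$. By \eqref{eq:llr} and \eqref{eq:Abound},
\[
V^q_{k+1}(v)-V^q_k(v)=\frac{\theta_k}{4\Gamma}\E^q\Big[\sum_{w\prec\sigma}\KL_w(q\|p)\Big|v\Big]=\frac{\theta_k\kappa+\E^q[A^{H_k}(v,\sigma)|v]}{4\Gamma}\le\theta_k\kappa+\frac{\theta_k}4.
\]
Taking $q=\pi_{k+1}$ shows that
\begin{equation}\label{eq:cool}
H_{k+1}\le H_k+\theta_k/4
\end{equation}
on $\cA_{k+1}$. Outside $\cA_{k+1}$ the two functions agree.

\emph{Computing $f_k$.} Let $\zeta=\theta_S^2/(144N^3)$. We maintain a computed function $f$ and, for the analysis, a subsolution $\bar f$ with $\|f-\bar f\|\le\zeta$. An update replaces $\bar f$ by $\cN f$, and replaces $f$ by a uniform $\zeta$-approximation of $\cN f$. We initialize by one update from $f=0$, which gives $\bar f=\E^p[g|\,\cdot\,]$ and $\|H_0-\bar f\|\le\theta_0/2$.

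Suppose that $\|H_k-\bar f\|\le\theta_k/2$. Then $\|f\|,\|\bar f\|\le2$, and Lemma~\ref{lem:newton} gives
\[
\|H_k-\cN f\|\le\|H_k-\cN\bar f\|+\|\cN\bar f-\cN f\|\le\tfrac12\|H_k-\bar f\|+\theta_k/(16N).
\]
After $\lceil\log_2(4N)\rceil$ updates we thus have $\|H_k-\bar f\|\le\theta_k/(4N)$, and $f_k=f$ satisfies \eqref{eq:fk}. Lowering temperatures does not decrease $\cT$, so $\bar f$ is also a subsolution for $\tau_{k+1}$. By \eqref{eq:cool} and $N\ge3$ we have $\|H_{k+1}-\bar f\|\le\theta_k/3\le\theta_{k+1}/2$. So the next stage can start.

There are $O(\ln^3(Z/\gamma))$ updates. We realize each of them by a finite-precision sample mean for \eqref{eq:rollout}. Each update has its own random seed, which is used at all nodes, so every computed $f$ is a deterministic function of the node and the seeds. Apply Hoeffding's inequality and a union bound over the fewer than $2^{N+1}$ nodes. With $(Z/\gamma)^c$ samples, all updates have accuracy $\zeta$ with probability at least $1-\gamma/2$ over the seeds. One evaluation of a computed function, including the temperatures it needs, makes at most $(Z/\gamma)^c$ evaluations of earlier computed functions. This gives the stated time bound.

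\emph{The pair.} Fix seeds for which all updates are accurate. Let $T$ be the indicator of the leaves in $\cA_{S+1}$, and let $q^*$ be the strategy $q^f$ used in the last update. It can be sampled exactly by computing its probabilities to increasing precision. We have $\E^{q^*}[g]\ge V_S^{q^*}(\varnothing)\ge H_S(\varnothing)-\theta_S$. Take $\sigma$ as in \eqref{eq:Abound} with $k=S$ and $v=\varnothing$. Verifier steps preserve the mean of $H_S$, so every strategy $q$ satisfies
\[
\E^q[gT]\le\E^q[H_S(\sigma)]=H_S(\varnothing)+\E^q[A^{H_S}(\varnothing,\sigma)]\le\E^{q^*}[g]+(\Gamma+1)\theta_S\le\E^{q^*}[g]+\gamma/2.
\]
If a leaf lies in $\cA_k\setminus\cA_{k+1}$, then by \eqref{eq:fk} and \eqref{eq:llr} the likelihood ratio of $\pi_k$ to $p$ exceeds $e^{\Lambda-1}$ on some segment of its path. Under $p$, the maximal inequality for each of the $N$ starting depths bounds the probability of this by $Ne^{1-\Lambda}$. Hence $\E^p[T]\ge1-\gamma/2$. Finally, let each algorithm draw its seeds at the start. Averaging both inequalities over the seeds loses at most another $\gamma/2$.
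\end{proof}

\section{Computational complexity of non-trivial zero-knowledge arguments}\label{sec:crypto}

\subsection{Arguments, one-way functions, and cited reductions}\label{sec:defs}

Let $\mathcal P$ and $\mathcal Q$ be the classes of families of randomized circuits of size $n^{O(1)}$ and $\exp((\ln n)^{O(1)})$, respectively, and let $\cC\in\{\mathcal P,\mathcal Q\}$. A \emph{$\cC$-secure one-way function} is a polynomial-time function which every family in $\cC$ inverts with probability $n^{-\omega(1)}$ on uniform inputs. We say that $\NP$ is \emph{hard for} $\cC$ if there is $L\in\NP$ such that every deterministic family in $\cC$ decides $L$ correctly at only finitely many input lengths. For $\cC=\mathcal P$ this is the statement $\NP\not\subseteq\mathsf{ioP/poly}$.

\begin{defi}\label{def:zk}
A \emph{$\cC$-secure zero-knowledge argument} for a language $L$ consists of a probabilistic polynomial-time verifier, an arbitrary prover, and a probabilistic polynomial-time simulator with the following property. For all $P^*,D\in\cC$, all sufficiently large $n$, and all $x\in\{0,1\}^n$:
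\begin{enumerate}[(i)]
\item if $x\in L$, then the prover is accepted with probability at least $1-\eps_c(n)$;
\item if $x\notin L$, then $P^*$ is accepted with probability at most $\eps_s(n)$;
\item if $x\in L$, then $D(x,\cdot)$ distinguishes the honest verifier's view from the simulator's output with advantage at most $\eps_z(n)$.
\end{enumerate}
The argument is \emph{admissible} if \eqref{eq:gap} holds with $\delta(n)\ge n^{-O(1)}$ and at least one of the following is true: (a) it has $O(\log n)$ rounds; (b) $\delta$ is a positive constant; (c) $\cC=\mathcal Q$.
\end{defi}

A \emph{function family} $(f_x)$ consists of maps $f_x\colon\{0,1\}^{\lambda(|x|)}\to\{0,1\}^*$, where $\lambda$ is a polynomial and $f_x(s)$ is computable from $(x,s)$ in polynomial time. An algorithm $I$ \emph{inverts $f_x$ with probability} $\alpha$ if $I(x,f_x(s))$ is a preimage of $f_x(s)$ with probability at least $\alpha$ for uniform $s$. We use three standard results. The reductions in the first two are black-box and treat each $x$ separately (cf.\ \cite{OW,Vad,HN} for their use with an auxiliary input).
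\begin{enumerate}[(F1)]
\item (Impagliazzo \& Luby \cite{IL}, with Yao \cite{Yao}.) For every function family $(\phi_x)$ and every polynomial $Q$ there are a function family $(f_x)$ and a probabilistic polynomial-time oracle algorithm $R$ with the following property for all large $|x|$. If $I$ inverts $f_x$ with probability $1/4$, then for uniform $s$ the pairs $(s,\phi_x(s))$ and $(R^I(x,\phi_x(s)),\phi_x(s))$ have total variation distance at most $1/Q(|x|)$.
\item (H{\aa}stad et al.\ \cite{HILL}, with \cite{Yao}.) For every function family $(f_x)$ there are a polynomial $\kappa$, a polynomial-time map $G(x,s,1^M)\in\{0,1\}^M$ with $|s|=\kappa(|x|)$, and a probabilistic polynomial-time oracle algorithm $R$ with the following property for polynomially bounded $M$ and all large $|x|$. If $C$ distinguishes $G(x,s,1^M)$, for uniform $s$, from a uniform string with advantage at least $1/2$, then $R^C$, given $1^M$, inverts $f_x$ with probability $1/2$.
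\item (Yao \cite{Yao}.) If there is no $\cC$-secure one-way function, then for every function family $(f_x)$ some $I\in\cC$ has, for infinitely many $n$, inversion probability at least $9/10$ on average over $x\in\{0,1\}^n$.
\end{enumerate}

\subsection{Decision procedures from certified strategies}

\begin{propo}\label{prop:decide}
Let $\cC\in\{\mathcal P,\mathcal Q\}$ and let $L$ have an admissible $\cC$-secure zero-knowledge argument. Then there is a function family $(f_x)$ with the following property. For every $I\in\cC$ there is a deterministic family $(C_n)\in\cC$ such that for all large $n$ and all $x\in\{0,1\}^n$:
\begin{enumerate}[\upshape(i)]
\item if $x\in L$, then $C_n(x)=1$;
\item if $x\notin L$ and $I$ inverts $f_x$ with probability $1/2$, then $C_n(x)=0$.
\end{enumerate}
\end{propo}

\begin{proof}[Proof of Proposition~\ref{prop:decide}]
After padding, real and simulated views are leaves as in Lemma~\ref{lem:transfer}, with the verifier's coins written last. Let $\mu_x$ be the distribution of the simulated view. Let $\eta\in(\delta/16,\delta/8]$ be a power of $1/2$.

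\emph{The model.} Let $N'\in[N,2N)$ be a power of two. Let $\phi_x$ map simulator coins and an index $i\in\{0,\dots,N'-1\}$ to $i$ and the first $\min\{i,N\}$ bits of the simulated view. Let $(f_x)$ be given by (F1) for a polynomial $Q\ge4N/\eta$. Given a node $v$, we apply $R^I$ to $(|v|,v)$, run the simulator on the returned coins, and read bit number $|v|+1$. Let $\pi(v)$ be the probability that this bit is $1$. If $I$ inverts $f_x$ with probability $1/4$, then
\[
\sum_{i=0}^{N-1}\E_{z\sim\mu_x}\big|\pi(z_{\le i})-\mu_x(1|z_{\le i})\big|\le N'/Q\le\eta/2.
\]
Let $\Pi$ be the least power of two with $\Pi\ge(4N/\eta)^2$, and let $\rho$ consist of independent coins for $\Pi$ runs of this procedure. Let $p_\rho(1|v)$ be the mean of the $\Pi$ bits, projected onto $[1/\Pi,1-1/\Pi]$. For fixed $x$ and $\rho$ this is a deterministic circuit, and
\[
\E_\rho|p_\rho(1|v)-\pi(v)|\le2\Pi^{-1/2}\le\eta/(2N).
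\]
Couple the bits one at a time. If $I$ inverts $f_x$ with probability $1/4$, we find that the leaf distribution of $p_\rho$ is within total variation distance $\eta$ of $\mu_x$, on average over $\rho$.

\emph{The prover and the distinguisher.} Apply Lemma~\ref{lem:transfer} with $p=p_\rho$ and $K=4/\eta$. Here $Z$ is polynomial in $n$ and the size of $I$. Take the certified pair from Proposition~\ref{prop:short}, \ref{prop:const}, or \ref{prop:quasi} in case (a), (b), or (c), respectively. In each case its running time $X$ is within the size bounds of $\cC$.

Let $P^*$ draw $\rho$ and play $q^*$. Let $D^*$ draw $\rho$ and output $1$ with probability $D(z)$. Stop both after $mX/\eta$ further steps, with default messages and default output $0$. Then $P^*,D^*\in\cC$, and each is stopped with probability at most $\eta$.

Let $n$ be large, let $x\in L$, and let $I$ invert $f_x$ with probability $1/4$. Average \eqref{eq:transfer} over $\rho$, with $q$ the strategy of the honest prover. The term $4/K$, the model error, and the two truncations cost at most $\eta$ each. By completeness and zero-knowledge, $P^*$ is accepted with probability at least
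\[
1-\eps_c-\eps_z-4\eta\ge\eps_s+\delta/2.
\]
If $x\notin L$, then $P^*$ is accepted with probability at most $\eps_s$.

\emph{The decision.} Estimate the inversion probability of $I$ on $f_x$ with error less than $1/8$, and output $1$ if the estimate is below $3/8$. Otherwise estimate the acceptance probability of $P^*$ with error less than $\delta/8$ by running it against the verifier. Output $1$ exactly if this estimate exceeds a hard-wired number within $\delta/8$ of $\eps_s+\delta/4$. If both estimates are accurate, then (i) and (ii) hold. Polynomially many samples make the failure probability smaller than $2^{-n}$ for each $x$. So one choice of coins works for all $x\in\{0,1\}^n$, and we hard-wire it.
\end{proof}

\subsection{One-way functions from non-trivial arguments}

The passage from one-sided decision procedures to one-way functions follows \cite{HN,LMP}.

\begin{theo}\label{thm:main}
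Let $\cC\in\{\mathcal P,\mathcal Q\}$, assume that $\NP$ is hard for $\cC$, and assume that every language in $\NP$ has an admissible $\cC$-secure zero-knowledge argument. Then $\cC$-secure one-way functions exist.
\end{theo}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that they do not exist, and let $L\in\NP$. Let $(f_x)$ be given by Proposition~\ref{prop:decide} for $L$, and let $G,\kappa$ be given by (F2). Choose $e\in\N$ with $n+\kappa(n)+3\le n^e$ for all large $n$, and put $n(M)=\lfloor M^{1/e}\rfloor$. The language
\[
L'=\big\{G(x,s,1^M):M\in\N,\ |x|=n(M),\ |s|=\kappa(n(M))\big\}
\]
is in $\NP$. For large $M$ it contains at most one eighth of $\{0,1\}^M$.

Let $(f'_w)$ be given by Proposition~\ref{prop:decide} for $L'$. By (F3) and Markov's inequality, for infinitely many $M$ some fixed $I'\in\cC$ inverts $f'_w$ with probability $1/2$ for at least four fifths of all $w\in\{0,1\}^M$. For large such $M$ the resulting circuit $C'_M$ accepts all strings of $L'$ of length $M$, and it rejects a fraction at least $\frac45-\frac18>\frac12$ of all strings. It therefore distinguishes the output of $G(x,\cdot,1^M)$ from a uniform string for every $x$ of length $n(M)$.

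Since $M<(n(M)+1)^e$, (F2) yields $I\in\cC$ which, for infinitely many $n$, inverts $f_x$ with probability $1/2$ for all $x\in\{0,1\}^n$. By Proposition~\ref{prop:decide}, a deterministic family in $\cC$ decides $L$ at all large lengths of this kind. As $L$ was arbitrary, this contradicts the hardness of $\NP$.
\end{proof}

Theorem~\ref{thm:intro} is the case $\cC=\mathcal P$ of Theorem~\ref{thm:main}.

\subsection{A query lower bound beyond logarithmically many rounds}

\begin{theo}\label{thm:lower}
Let $k,s\in\N$, let $d=s^4$, and consider $dk$ rounds, each consisting of a uniform verifier bit followed by a prover bit. Then there are distributions $\mathcal D_0,\mathcal D_1$ on predicates $\phi\colon\{0,1\}^{2dk}\to\{0,1\}$ such that
\begin{enumerate}[\upshape(i)]
\item for $\phi$ in the support of $\mathcal D_0$, every prover achieves $\phi=1$ with probability at most $1-16^{-k}$;
\item for $\phi$ in the support of $\mathcal D_1$, some prover always achieves $\phi=1$ and produces each transcript with probability at most $16^k2^{-2dk}$;
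\item an algorithm with $Q$ queries to $\phi$ distinguishes $\mathcal D_0$ from $\mathcal D_1$ with advantage at most $Q(3/s)^k$.
\end{enumerate}
\end{theo}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Consider a tree of depth $k$ in which the children of each vertex are indexed by $w=(y_1,a_1,\dots,y_d,a_d)\in\{0,1\}^{2d}$. Every vertex has a type in $\{0,1\}$, and under $\mathcal D_\iota$ the root has type $\iota$. Each inner vertex draws independent uniform signs $\rho(u)$ for all strings $u$ of even length less than $2d$. It sets
\[
G_0(w)=\sum_{i=1}^d\rho(w_{\le2i-2})(-1)^{y_i},\qquad G_1(w)=\sum_{i=1}^d\rho(w_{\le2i-2})(-1)^{a_i}.
\]
If the vertex has type $\iota$, then its children independently receive type $1$ with probability $\psi(G_\iota(w))$. Here $\psi(t)$ is the projection of $\frac12+t/\sqrt d$ onto $[0,1]$. The predicate $\phi$ gives the types of the leaves.

By the Paley--Zygmund inequality and symmetry, a sum of $d$ independent uniform signs is at least $\sqrt d/2$ with probability at least $3/32>1/16$. At a vertex of type $0$, the terms of $G_0$ are independent uniform signs against every prover. So the next vertex has type $0$ with probability at least $1/16$, which proves (i). At a vertex of type $1$, the prover draws a uniform sign sequence conditioned on having sum at least $\sqrt d/2$, and he makes the terms of $G_1$ equal to it. The next vertex then has type $1$, and each $w$ has probability at most $16\cdot2^{-2d}$. This proves (ii).

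For (iii) we simulate queries to the types at one depth by queries to the types at the previous depth. For each parent we generate two versions of its signs on demand, one for each type. When a query $w$ visits a prefix $u=w_{\le2i-2}$ for the first time, we draw one uniform sign. We define $\rho(u)$ in version $\iota$ so that the $i$th term of $G_\iota(w)$ equals this sign. The child's type is drawn in both versions from one fresh uniform variable. Repeated queries are answered from memory. Each version has the correct distribution.

The $i$th terms of the two sums for $w$ can differ only if $w$ branches off at step $i$ from the first query which visited $w_{\le2i-2}$. Each earlier query causes this for at most one $i$. So for the $j$th distinct query below a parent the sums differ by at most $2(j-1)$. For $j\le s$ the two answers therefore differ with conditional probability at most $2s/\sqrt d=2/s$. We return the common answer until the answers differ or the $s$th distinct query below this parent arrives. At that moment we query the parent's type, and we use the corresponding version from then on.

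This simulation is exact, and it multiplies the expected number of queries by at most $2/s+1/s$. After $k$ such steps the type of the root is queried with probability at most $Q(3/s)^k$. Until it is queried, the execution does not depend on it. This proves (iii).
\end{proof}

To interpret Theorem~\ref{thm:lower}, let $L\in\NP$. On input $x$ give the verifier an oracle $\phi$, drawn from $\mathcal D_1$ if $x\in L$ and from $\mathcal D_0$ otherwise. With probability $16^{-k}$ he plays the game above and accepts if $\phi=1$. Otherwise he asks for a witness. The simulator always outputs the game branch with uniform bits, so its distribution is known exactly. By (i) and (ii) this public-coin protocol has
\[
\eps_c=0,\qquad\eps_s=16^{-k}-256^{-k},\qquad\eps_z=1-16^{-k}
\]
against unbounded adversaries, and its gap is $256^{-k}$.

Take $k=\lceil\log_2n\rceil$ and let $s\to\infty$ arbitrarily slowly. Then the protocol is non-trivial and has $O(s^4\log n)$ rounds. By (iii), polynomially many oracle queries can be answered from $\mathcal D_0$ with negligible error, whether or not $x\in L$. So knowledge of the simulator and black-box access to the verifier do not help to decide $L$. In this sense the bound $O(\log n)$ in Theorem~\ref{thm:intro}(a) is optimal.

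\begin{thebibliography}{99}\small
\bibitem{BJKK} C.~Beck, A.~Jentzen, K.~Kleinberg, T.~Kruse. Nonlinear Monte Carlo methods with polynomial runtime for Bellman equations of discrete time high-dimensional stochastic optimal control problems. arXiv:2303.03390 (2023).
\bibitem{BHT} I.~Berman, I.~Haitner, A.~Tentes. Coin flipping of any constant bias implies one-way functions. \emph{J. ACM} 65 (2018).
\bibitem{Cen} S.~Cen, C.~Cheng, Y.~Chen, Y.~Wei, Y.~Chi. Fast global convergence of natural policy gradient methods with entropy regularization. \emph{Oper. Res.} 70 (2022).
\bibitem{CHK} S.~Chakraborty, J.~Hulett, D.~Khurana. On weak NIZKs, one-way functions and amplification. CRYPTO 2025.
\bibitem{CHKT} S.~Chakraborty, J.~Hulett, D.~Khurana, K.~Tomer. Non-trivial zero-knowledge implies one-way functions. arXiv:2602.17651 (2026).
\bibitem{CLV} R.~Chatterjee, Y.~Li, P.~N.~Vasudevan. Weak zero-knowledge and one-way functions. arXiv:2602.16156 (2026).
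\bibitem{EHJK} W.~E, M.~Hutzenthaler, A.~Jentzen, T.~Kruse. On multilevel Picard numerical approximations for high-dimensional nonlinear parabolic partial differential equations and high-dimensional nonlinear backward stochastic differential equations. arXiv:1708.03223 (2017).
\bibitem{EKM} E.~Even-Dar, S.~Kakade, Y.~Mansour. Online Markov decision processes. \emph{Math. Oper. Res.} 34 (2009).
\bibitem{GSP} M.~Geist, B.~Scherrer, O.~Pietquin. A theory of regularized Markov decision processes. ICML 2019.
\bibitem{Giles} M.~B.~Giles. Multilevel Monte Carlo path simulation. \emph{Oper. Res.} 56 (2008).
\bibitem{GMW} O.~Goldreich, S.~Micali, A.~Wigderson. Proofs that yield nothing but their validity or all languages in NP have zero-knowledge proof systems. \emph{J. ACM} 38 (1991).
\bibitem{GMR} S.~Goldwasser, S.~Micali, C.~Rackoff. The knowledge complexity of interactive proof systems. \emph{SIAM J. Comput.} 18 (1989).
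\bibitem{HO} I.~Haitner, E.~Omri. Coin flipping with constant bias implies one-way functions. \emph{SIAM J. Comput.} 43 (2014).
\bibitem{HJMR} P.~Harsha, R.~Jain, D.~McAllester, J.~Radhakrishnan. The communication complexity of correlation. \emph{IEEE Trans. Inform. Theory} 56 (2010).
\bibitem{HILL} J.~H{\aa}stad, R.~Impagliazzo, L.~Levin, M.~Luby. A pseudorandom generator from any one-way function. \emph{SIAM J. Comput.} 28 (1999).
\bibitem{Hein} S.~Heinrich. Multilevel Monte Carlo methods. In \emph{Large-Scale Scientific Computing}, Springer, 2001.
\bibitem{HN} S.~Hirahara, M.~Nanashima. One-way functions and zero knowledge. STOC 2024.
\bibitem{HJKNW} M.~Hutzenthaler, A.~Jentzen, T.~Kruse, T.~A.~Nguyen, P.~von Wurstemberger. Overcoming the curse of dimensionality in the numerical approximation of semilinear parabolic partial differential equations. arXiv:1807.01212 (2018).
\bibitem{IL} R.~Impagliazzo, M.~Luby. One-way functions are essential for complexity based cryptography. FOCS 1989.
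\bibitem{LMP} Y.~Liu, N.~Mazor, R.~Pass. A note on zero-knowledge for NP and one-way functions. Cryptology ePrint Archive (2024).
\bibitem{Naor} M.~Naor. Bit commitment using pseudorandomness. \emph{J. Cryptology} 4 (1991).
\bibitem{Ost} R.~Ostrovsky. One-way functions, hard on average problems, and statistical zero-knowledge proofs. Structure in Complexity Theory 1991.
\bibitem{OW} R.~Ostrovsky, A.~Wigderson. One-way functions are essential for non-trivial zero-knowledge. ISTCS 1993.
\bibitem{Vad} S.~Vadhan. An unconditional study of computational zero knowledge. \emph{SIAM J. Comput.} 36 (2006).
\bibitem{Yao} A.~C.~Yao. Theory and applications of trapdoor functions. FOCS 1982.
\end{thebibliography}
\end{document}
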